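\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title[Nilpotency and intermediate Ricci curvature]
{Nilpotency, intermediate Ricci curvature, and the gradient flow of a travelling wave}
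\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a closed $n$-manifold has almost nonnegative $k$-th intermediate Ricci curvature, then its homotopy groups in degrees at most $n-k$ are finitely generated, and a subgroup of finite index in the fundamental group acts on them nilpotently. The bound $n-k$ cannot be replaced by $n-k+1$. If $2k\le n+1$, a finite cover of the manifold is a nilpotent space. The case $k=1$ is the Nilpotency Theorem of Kapovitch, Petrunin and Tuschmann.
\end{abstract}

\maketitle

\section{Introduction}

Kapovitch, Petrunin and Tuschmann \cite{KPT} discovered that almost nonnegative sectional curvature restricts the action of the fundamental group on all higher homotopy groups. In this article we determine how much of the curvature hypothesis is needed in each degree.

Let $1\le k\le n-1$. We write $\Ric_k\ge\kappa$ for a Riemannian $n$-manifold if
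\[
\tfrac1k\bigl(\sec(v,e_1)+\dots+\sec(v,e_k)\bigr)\ge\kappa
\]
for all orthonormal vectors $v,e_1,\dots,e_k$. The condition becomes weaker as $k$ grows. It bounds the sectional curvature when $k=1$ and the Ricci curvature when $k=n-1$.

\begin{defn}
A closed connected manifold has \emph{almost nonnegative $\Ric_k$} if it carries metrics with $\Ric_k\ge-1$ and arbitrarily small diameter.
\end{defn}

\subsection{}
The closest earlier results are the following.
\begin{enumerate}[$\diamond$]
\item For $k=1$, the fundamental group is virtually nilpotent by Fukaya and Yamaguchi \cite{FY}, and a finite cover is a nilpotent space by \cite[Theorem A]{KPT}. Wiemeler \cite{Wi} obtained stronger conclusions in the presence of certain torus actions.
\item Kapovitch and Wilking \cite{KW} showed that if $\Ric_{n-1}\ge-1$ and the diameter is small in terms of $n$, then the fundamental group has a nilpotent subgroup of index at most $C(n)$. This extends \cite[Theorem B]{KPT} to every $k$.
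\item The proof of \cite[Theorem A]{KPT} uses Yamaguchi's fibration theorem, which fails for Ricci curvature by examples of Anderson \cite{An}.
\item Bounds on $\Ric_k$ make distance functions partially concave. This was applied to open manifolds by Wu \cite{Wu} and Shen \cite{Sh}, and to noncollapsed manifolds by Reiser and Zarei \cite{RZ}.
\item Reiser and Wraith \cite{RW} proved a surgery theorem for $\Ric_k>0$. It shows that Gromov's Betti number bound fails for $k\ge\lfloor n/2\rfloor+2$.
\end{enumerate}

\subsection{}
A group acts \emph{nilpotently} on a module if the module has a finite filtration by submodules with trivial action on the successive quotients. A connected space is \emph{nilpotent} if its fundamental group is nilpotent and acts in this way on each higher homotopy group.

\begin{main}[Nilpotency Theorem]\label{A}
Let $M$ be a closed $n$-manifold with almost nonnegative $\Ric_k$.
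\begin{enumerate}[(i)]
\item For $2\le i\le n-k$ the abelian group $\pi_iM$ is finitely generated, and a subgroup of finite index in $\pi_1M$ acts on it nilpotently.
\item If $2k\le n+1$, then $M$ is finitely covered by a nilpotent space. The same holds if $2k=n+2$ and $\chi(M)=0$.
\end{enumerate}
\end{main}

For $k=1$ this gives a proof of \cite[Theorem A]{KPT} without the fibration theorem. For the conclusion on $\pi_2$, a bound on $\Ric_{n-2}$ is enough.

\begin{ex}
Consider the mapping torus $M^7$ of the diffeomorphism $(x,y)\mapsto(xy,yxy)$ of $\mathbb S^3\times\mathbb S^3$. A generator of $\pi_1M$ acts on $\pi_3M=\Z^2$ by a hyperbolic matrix. It is deduced in \cite{KPT} that $M$ does not have almost nonnegative sectional curvature. By Theorem~\ref{A}, it does not even have almost nonnegative $\Ric_4$.
\end{ex}

\subsection{}
Both conclusions of Theorem~\ref{A}(i) can fail in the next degree.

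\begin{main}[Sharpness]\label{B}
Let $i\ge2$ and $n\ge2i+1$. There is a closed $n$-manifold $M$ with almost nonnegative $\Ric_{n-i+1}$ such that $\pi_1M=\Z^{i+1}$ and the module $\pi_iM$ has $\Z[\pi_1M]$ as a direct summand.
\end{main}

Thus, for $n\ge2i+1$, the conclusion on $\pi_i$ holds for all $M$ exactly when $k\le n-i$. Also, the first assertion of Theorem~\ref{A}(ii) fails whenever $2k\ge n+3$. This decides all pairs $(n,k)$ with $n$ odd. For even $n$, our results leave the single value $k=n/2+1$, where the question is reduced to the Euler characteristic.

\subsection{}
Theorem~\ref{A}(i) is a consequence of a statement about a single metric.

\begin{main}[Uniform version]\label{C}
There are positive constants $d(n)$ and $d(n,b)$ such that the following holds for every closed connected $n$-manifold $M$ with $\Ric_k\ge-1$.
\begin{enumerate}[(i)]
\item If $\diam M\le d(n)$, then $\pi_iM$ is finitely generated for $2\le i\le n-k$.
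\item If the Betti numbers of the universal cover in degrees at most $n-k$ do not exceed $b$, and $\diam M\le d(n,b)$, then a subgroup of finite index in $\pi_1M$ acts nilpotently on these groups.
\end{enumerate}
\end{main}

We do not bound the index in (ii) in terms of the dimension.

\subsection{}
The article is organized as follows.

Section~\ref{s:flow} contains the geometry. There we show that cycles of dimension at most $n-k$ in the universal cover can be moved to infinity at a controlled exponential cost.

Section~\ref{s:nil} derives Theorems~\ref{C} and~\ref{A} from this.

Section~\ref{s:ex} proves Theorem~\ref{B}, and Section~\ref{s:open} lists what remains open.

\section{Intermediate Ricci curvature and the gradient flow}\label{s:flow}

Let $X$ be the universal Riemannian cover of a closed connected $n$-manifold $M$, and let $\Gamma=\pi_1M$. Fix a smooth triangulation of $M$ and lift it to $X$.

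\subsection{Height functions}
For a nonzero homomorphism $\xi\colon\Gamma\to\R$ put
\[
\|\xi\|=\sup\{\xi(g)/d(x,gx): x\in X,\ g\ne1\},
\]
and put $\|0\|=0$. The supremum is finite since $\xi$ is represented by a closed $1$-form.

Suppose $\|\xi\|=1$ and fix $p\in X$. The function
\[
U(x)=\inf_{g\in\Gamma}\bigl(\xi(g)+d(x,gp)\bigr)
\]
is finite and $1$-Lipschitz, and $U(gx)=U(x)+\xi(g)$.

For each $r>0$ there is a segment of length $r$ along which $U$ increases by $r$. Otherwise, cocompactness gives $\lambda<1$ with $U(y)-U(x)\le\lambda r$ whenever $d(x,y)\le r$. Then $N\xi(g)\le\lambda(Nd(x,gx)+r)$ for all positive integers $N$, so $\|\xi\|\le\lambda$, a contradiction.

Either end of such a segment can be translated to within $\diam M$ of a given point. Hence, if $\diam M\le\eps/2$, then for every $x$, every $r>0$ and either sign there is a unit speed path $\beta\colon[0,r]\to X$ starting at $x$ with
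\begin{equation}\label{e:U}
\bigl|U(\beta(s))-(U(x)\pm s)\bigr|\le\eps\qquad(0\le s\le r).
\end{equation}

\begin{thm}[Transport of cycles]\label{t:transport}
There are $\eps=\eps(n)>0$ and $\Lambda=\Lambda(n)>0$ with the following property. Suppose that $\Ric_k\ge-1$, $\diam M\le\eps/2$ and $\|\xi\|=1$. Let $Z$ be an integral $i$-cycle in $X$, where $1\le i\le n-k$.

Then, for every sufficiently large $T$, the cycle $Z$ is homologous to a smooth cycle which is transverse to the triangulation and meets the $(n-i)$-skeleton at most $e^{\Lambda T}$ times, counted with multiplicity, and only at points where $U\le-T$.
\end{thm}

The proof occupies the rest of the section. Increasing $k$, we may assume $k=n-i$. Let $S\subset X$ be the $k$-skeleton.

The letter $C$ denotes positive constants that depend only on $n$; in particular, they do not depend on $\eps$. The letter $B$ denotes constants that may depend on $M$, its triangulation, $U$, $Z$ and $\eps$. They do not depend on $T$ or on the parameters $\nu$ and $\theta$ introduced below.

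For a quadratic form $H$, let $\tr_PH$ be its trace on a subspace $P$, and let $\tr_jH$ be the maximum of $\tr_PH$ over $j$-dimensional $P$. The form $R_v(\zeta)=\langle R(\zeta,v)v,\zeta\rangle$ has $v$ in its kernel. So the curvature hypothesis gives
\begin{equation}\label{e:R}
\tr_{k+1}(-R_v)\le(k+1)|v|^2 .
\end{equation}

\subsection{An informal outline}
We keep $Z$ essentially fixed and push $S$ in the direction of increasing $U$. There are two difficulties. Inequality \eqref{e:R} controls the growth of $(k+1)$-dimensional volumes under gradient flows, whereas $S$ has dimension $k$. Also, without Toponogov's theorem, a gradient curve may stall.

We use the gradient flow of a solution of a Hamilton--Jacobi equation. Such a solution is a minimum of smooth functions, and a number $\sigma$ measures the spread of their gradients. Where $\sigma>0$, the direction across the crease supplies the missing dimension. This bounds the growth of $J/\sqrt\sigma$, where $J$ is the $k$-dimensional Jacobian.

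Our solution is a wave whose fronts travel at unit speed. A gradient curve that falls behind is overtaken by one front after another. Each time, $\sigma$ jumps from nearly zero to a definite size, so $J/\sqrt\sigma$ drops by a large factor. Consequently the part of $S$ that falls behind has exponentially small volume.

Differential inequalities for quantities like $\sigma$ were used in \cite{ACNS,CMS} to show that singularities of Hamilton--Jacobi equations persist. Here such an inequality is coupled with the Jacobian. We turn to the details.

\subsection{Smoothing}
On $X\times\R$ we write $D^2$ for the full Hessian, and $\nabla$, $\nabla^2$ for derivatives along $X$. The following variant of the usual smoothing of a minimum retains the negative term that the smoothing produces.

\begin{lem}\label{l:smooth}
Let $K$ be $X\times\R$ or $X\times[0,\infty)$, and let $u\colon K\to\R$. Suppose each $y\in K$ has a \emph{support}: a smooth function $h_y$ on the ball of a fixed radius about $y$ in $X\times\R$, with $h_y(y)=u(y)$ and $h_y\ge u$ where both are defined. Suppose that the derivatives of the supports of orders $1,2,3$ are uniformly bounded.

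Then for each large $\nu$ there is a smooth function $F$ near $K$ with the following properties on $K$. Each derivative of $F$ of positive order is bounded, and $|F-u|\le1/\nu$. For each $y\in K$ there is a probability measure on finitely many supports $h=h_{y'}$ with $d(y,y')\le1/\nu$ such that, at $y$,
\begin{align*}
|dF-\E\,dh|&\le1/\nu,\\
D^2F(e,e)&\le\E\,D^2h(e,e)-\nu\Var\bigl(dh(e)\bigr)+|e|^2/\nu
\end{align*}
for every tangent vector $e$. Here $\E$ and $\Var$ denote mean and variance.
\end{lem}

\begin{proof}
Choose, in this order, $\lambda\ll\nu^{-2}$, $r\ll\lambda$ and $r'\ll\lambda r^2$. Let $\{y_a\}$ be a maximal $r'$-separated subset of $K$. Let $q_a$ be the second order Taylor polynomial of $h_{y_a}$ in normal coordinates at $y_a$, plus $\lambda\,d(y_a,\cdot)^2$. On the $2r$-ball about $y_a$, the difference $q_a-h_{y_a}$ is $O(\lambda)$ in $C^2$ and is at least $\lambda\,d(y_a,\cdot)^2/2$. If $y_a$ is nearest to $y\in K$, then $u(y_a)\le h_y(y_a)$ gives $q_a(y)\le u(y)+\lambda r^2/4$.

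Take radial cutoffs $\psi_a$ supported in these balls and equal to $1$ on the $r$-balls. Put
\[
F=-\tfrac1N\log\sum\nolimits_a\psi_ae^{-Nq_a}.
\]
At each $y\in K$ the number of terms is bounded. Those with $d(y,y_a)\ge r$ have relative size at most $e^{-N\lambda r^2/4}$, so their effect on the $2$-jet of $F$ tends uniformly to zero as $N\to\infty$. Give the other terms weights proportional to $e^{-Nq_a(y)}$. Up to errors tending to zero,
\[
dF=\E\,dq,\qquad D^2F(e,e)=\E\,D^2q(e,e)-N\Var(dq(e)).
\]
Take $N\ge\nu$ large. First replace $N$ by $\nu$ in the last term, which can only increase the right side. Then replace $q$ by $h$, at a cost of $O(\nu\lambda)|e|^2$. The remaining assertions follow from the construction and the compactness of $M$.
\end{proof}

\subsection{The travelling wave}
Let $c$ be the $6$-periodic function on $\R$ given by
\[
c(z)=0\ \text{ on }[0,2],\qquad c(z)=z-2\ \text{ on }[2,4],\qquad c(z)=2\ \text{ on }[4,6).
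\]
Put
\[
W(z)=\int_0^zc,\qquad V_0=W-c+\tfrac12c^2 .
\]
The function $V_0$ is continuous, and its derivative on the three intervals is $0$, $2c-1$ and $2$. All jumps of the derivative are downward. Hence $V_0$ is $3$-Lipschitz and $V_0(z)-z^2$ is concave. On $X\times\R$ we use the moving coordinate
\[
z(x,t)=U(x)-t .
\]

\begin{lem}\label{l:V}
There is a smooth function $V$ on $X\times\R$, with each derivative of positive order bounded, such that
\[
|V-V_0(z)|\le5\eps,\qquad|dV|\le C,\qquad\tr_{k+1}\nabla^2V\le C .
\]
\end{lem}

\begin{proof}
The function $G_0(s)=\max_z\bigl(V_0(z)-(z-s)^2\bigr)$ is $3$-Lipschitz. By concavity, $V_0(z)=\min_s\bigl(G_0(s)+(z-s)^2\bigr)$. Let $G$ be a mollification of $G_0$ with $|G-G_0|\le\eps$, and put
\[
\hat V(x,t)=\min_{y\in X}\bigl(G(U(y)-t)+d(x,y)^2\bigr).
\]
Since $U$ is $1$-Lipschitz and satisfies \eqref{e:U}, we have $|\hat V-V_0(z)|\le4\eps$.

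A minimizing point $y$ has $d(x,y)\le3$. Let $\gamma\colon[0,1]\to X$ be a shortest geodesic from $y$ to $x$, and extend $\zeta\in T_xX$ to a parallel field along it. Then
\[
h(\exp_x\zeta,t')=G(U(y)-t')+\int_0^1\bigl|\partial_s\exp_{\gamma(s)}(s\zeta)\bigr|^2ds
\]
is a support for $\hat V$ at $(x,t)$. At this point $|dh|\le C$ and
\[
\nabla^2h(\zeta,\zeta)=2\int_0^1\bigl(|\zeta|^2-s^2R_{\gamma'}(\zeta)\bigr)ds .
\]
Apply \eqref{e:R} and Lemma~\ref{l:smooth}.
\end{proof}

Next we choose initial data with a narrow bump along $S$. Let $f$ be a smooth $3$-Lipschitz function on $X$, with each derivative of positive order bounded and $|f-W\circ U|\le\eps$. Let $r>0$ be small; it will be fixed in Lemma~\ref{l:u}. As $S$ is closed and nowhere dense, there is a smooth $\Gamma$-invariant function $\psi\colon X\to[0,\eps]$ which equals $\eps$ on $S$ and has a zero within distance $r$ of each point of $S$. Put $u_0=f+\psi$, and define
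\begin{align*}
\cA_t(\gamma)&=e^{-t}u_0(\gamma(0))+\int_0^te^{s-t}\Bigl(\tfrac12|\gamma'(s)|^2+V(\gamma(s),s)\Bigr)ds,\\
u(x,t)&=\min\{\cA_t(\gamma):\gamma(t)=x\}\qquad(t\ge0).
\end{align*}
Minimizers exist by the direct method, since $u_0$ and $V$ are Lipschitz. They satisfy
\begin{equation}\label{e:EL}
\gamma''+\gamma'=\nabla V,\qquad\gamma'(0)=\nabla u_0 .
\end{equation}
In particular their speed is at most $B$.

\begin{lem}\label{l:u}
For $r$ sufficiently small the following holds.
\begin{enumerate}[(a)]
\item $|u-W(z)|\le8\eps$.
\item Let $\gamma$ be a minimizer for $(x,t)$ with $t\ge1$. Then $|\gamma'|\le C$ on $[t-1,t]$, and for some $\bar z\in\R$,
\[
|\bar z-z(x,t)|\le C\eps^{1/3},\qquad\bigl||\gamma'(t)|-c(\bar z)\bigr|\le C\eps^{1/3}.
\]
\item Every curve $\gamma$ starting in $S$ satisfies $\cA_1(\gamma)\ge u(\gamma(1),1)+\eps/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Along any curve, $z(s)=z(\gamma(s),s)$ satisfies $z'\le|\gamma'|-1$. Since $c\ge0$, almost everywhere
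\[
e^{-s}\bigl(e^sW(z)\bigr)'\le V_0(z)+\tfrac12|\gamma'|^2-\tfrac12\bigl(|\gamma'|-c(z)\bigr)^2 .
\]
Integration gives
\begin{equation}\label{e:cal}
\cA_t(\gamma)\ge W(z(t))-5\eps+\tfrac12\int_0^te^{s-t}\bigl(|\gamma'|-c(z)\bigr)^2ds .
\end{equation}

For the upper bound, solve $z_*'=c(z_*)-1$ backward from $z_*(t)=z(x,t)$. This is possible because backward solutions move away from the jumps of $c$. We have
\[
e^{-s}(e^sW(z_*))'=V_0(z_*)+\tfrac12c(z_*)^2 .
\]
Take a descending path $\beta$ from $x$ as in \eqref{e:U} and put $\gamma(s)=\beta(\int_s^tc(z_*))$. Then $|\gamma'|=c(z_*)$ and $|z-z_*|\le\eps$. Therefore $\cA_t(\gamma)\le W(z(x,t))+8\eps$.

(b) By (a) and \eqref{e:cal}, a minimizer satisfies $\int_{t-1}^t(|\gamma'|-c(z))^2\le C\eps$. Together with \eqref{e:EL} this gives $|\gamma'|,|\gamma''|\le C$ on $[t-1,t]$. It also gives a time $s\in[t-\eps^{1/3},t]$ with $\bigl||\gamma'(s)|-c(z(s))\bigr|\le C\eps^{1/3}$. Take $\bar z=z(s)$.

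(c) Suppose the inequality fails. Then (a) and \eqref{e:cal} give $\int_0^1|\gamma'|^2\le C$, with $C$ independent of $r$. Define $\tilde\gamma$ as follows. On $[0,r]$ it follows a segment of length at most $r$ from a zero of $\psi$ to $\gamma(0)$. On $[r,1]$ it follows $\gamma$, affinely reparametrized.

We have $d(\gamma(s),\tilde\gamma(s))\le C\sqrt r$, and the kinetic terms of the two actions differ by at most $Cr$. So
\[
\cA_1(\tilde\gamma)\le\cA_1(\gamma)-\eps/e+C\sqrt r .
\]
If $C\sqrt r\le\eps/10$, the right side is less than $u(\gamma(1),1)$, which is impossible.
\end{proof}

\begin{lem}\label{l:supp}
The function $u$ has supports as in Lemma~\ref{l:smooth} with the following properties. If $h$ is the support at $(x,t)$, then, at this point,
\begin{enumerate}[(a)]
\item $\nabla h=\gamma'(t)$ for a minimizer $\gamma$;
\item $\tr_{k+1}\nabla^2h\le C$, provided $t\ge1$;
\item the function $\partial_th+\frac12|\nabla h|^2+h-V$ and its differential vanish.
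\end{enumerate}
\end{lem}

\begin{proof}
Extend a minimizer $\gamma$ for $(x,t)$ to all times by \eqref{e:EL}. For $t=0$ use the solution of \eqref{e:EL} starting at $x$. Extend $\zeta\in T_xX$ to a parallel field, and put
\[
\varphi(s)=\max\{0,1+s-t\},\qquad\gamma_\zeta(s)=\exp_{\gamma(s)}(\varphi(s)\zeta).
\]
Define $h$ near $(x,t)$ by $h(\gamma_\zeta(t'),t')=\cA_{t'}(\gamma_\zeta)$. Then $h\ge u$, with equality at $(x,t)$.

The curve is varied only on a bounded time interval. Its speed is bounded, as are $V-u$ and the derivatives of $u_0$, of $V$ and of the curvature. So $h$ is defined on a ball of fixed radius, with uniform bounds on its derivatives.

The first variation formula and \eqref{e:EL} give (a). For $t\ge1$ the second variation formula reads
\[
\nabla^2h(\zeta,\zeta)=\int_{t-1}^te^{s-t}\bigl(|\zeta|^2-\varphi^2R_{\gamma'}(\zeta)+\varphi^2\nabla^2V(\zeta,\zeta)\bigr)ds .
\]
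So (b) follows from \eqref{e:R} and Lemmas~\ref{l:V} and~\ref{l:u}(b).

Let $Y$ be the velocity field of the curves $\gamma_\zeta$. Differentiating the definition of $h$ in $t'$ gives
\[
\partial_th+\tfrac12|\nabla h|^2+h-V=\tfrac12|\nabla h-Y|^2 .
\]
Thus (c) follows from (a).
\end{proof}

\subsection{The gradient flow}
Apply Lemma~\ref{l:smooth} to $u$ and these supports, and let $F$ be the result. Below, $o(1)$ tends to zero as $\nu\to\infty$, uniformly on $X\times[0,\infty)$. Put
\[
v=\nabla F,\qquad E=2(V-F-\partial_tF),\qquad\sigma=E-|v|^2 .
\]
The time-dependent field $v$ generates diffeomorphisms $\Phi_t$ of $X$ with $\Phi_0=\mathrm{id}$. A dot denotes the derivative along a trajectory, that is, along $\bar v=\partial_t+v$.

At a given point of $X\times[0,\infty)$, consider the supports $h$ that occur in Lemma~\ref{l:smooth}, and write
\[
w=\nabla h,\qquad H=\nabla^2h,\qquad\delta=w-v .
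\]
These are bounded by $B$. By Lemmas~\ref{l:smooth} and~\ref{l:supp}(c),
\begin{equation}\label{e:mom}
\E\delta=o(1),\qquad E=\E|w|^2+o(1),\qquad\sigma=\E|\delta|^2+o(1).
\end{equation}

For $t\ge2$ and large $\nu$ we have $\tr_{k+1}H\le C$. Moreover, by Lemma~\ref{l:u}(b) there is a number $\alpha=C\eps^{1/3}$ such that each $w$ then satisfies
\begin{equation}\label{e:speed}
\bigl||w|-c(\bar z)\bigr|\le\alpha\quad\text{for some $\bar z$ with }|\bar z-z|\le\alpha .
\end{equation}
We take $\eps$ so small that $\alpha\le1/100$. In particular $|v|\le3$ for $t\ge2$, and $|v|\le B$ for all $t$.

Fix a trajectory and a tangent $k$-plane at its initial point. Let $P=P(t)$ be the image of this plane under $d\Phi_t$, and let $J=J(t)$ be the Jacobian of $\Phi_t$ on it. Write $\delta_P$ for the orthogonal projection of $\delta$ to $P$.

\begin{lem}\label{l:ineq}
There are nonnegative quantities
\[
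a=\E|\delta_P|^2+o(1),\qquad b=\tfrac14\Var(|\delta|^2)+o(1)
\]
such that
\begin{align}
\dot J/J&\le\E\tr_PH-\nu a+o(1),\label{e:J}\\
\dot\sigma/2&\ge-\E H(\delta,\delta)-\sigma+\nu b+o(1).\label{e:sigma}
\end{align}
In particular, $\dot J/J\le B$ everywhere.
\end{lem}

\begin{proof}
Since $\dot J/J=\tr_P\nabla^2F$, Lemma~\ref{l:smooth} gives \eqref{e:J} with $a=\E|(w-\E w)_P|^2$.

Differentiating the definition of $\sigma$ gives
\[
\dot\sigma/2=d(V-F)(\bar v)-D^2F(\bar v,\bar v).
\]
Put $\bar w=\partial_t+w$. By Lemma~\ref{l:supp}(c), $D^2h(\bar w,\cdot)=d(V-h)+o(1)$. As $\bar v=\bar w-\delta$,
\begin{align*}
D^2h(\bar v,\bar v)&=H(\delta,\delta)+D^2h(\bar w,\bar w-2\delta)\\
&=H(\delta,\delta)+d(V-h)(\bar v-\delta)+o(1).
\end{align*}
By \eqref{e:mom} we have $\E\langle w,\delta\rangle=\sigma+o(1)$. So the mean of the last expression is
\[
\E H(\delta,\delta)+d(V-F)(\bar v)+\sigma+o(1).
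\]
Lemma~\ref{l:smooth} now gives \eqref{e:sigma} with $b=\Var(dh(\bar v))$. Finally, Lemma~\ref{l:supp}(c) gives
\[
dh(\bar v)=V-F+\tfrac12|v|^2-\tfrac12|\delta|^2+o(1),
\]
which yields the formula for $b$.
\end{proof}

\begin{klem}\label{l:key}
Let $\theta>0$. For all sufficiently large $\nu$, wherever $\sigma\ge\theta$,
\[
\frac{d}{dt}\log\frac J{\sqrt\sigma}\le
\begin{cases}B,&0\le t\le2,\\ C,&t\ge2.\end{cases}
\]
\end{klem}

\begin{proof}
By Lemma~\ref{l:ineq}, the left side is at most
\[
\E\Bigl[\tr_PH+H\Bigl(\frac\delta{\sqrt\sigma},\frac\delta{\sqrt\sigma}\Bigr)\Bigr]+1-\nu a-\frac{\nu b}\sigma+o(1).
\]
For every unit vector $e\perp P$ we have $\tr_PH+H(e,e)\le\tr_{k+1}H$. The distance from $\delta/\sqrt\sigma$ to the set of such vectors is at most
\[
\frac{2|\delta_P|}{\sqrt\sigma}+\frac{\bigl||\delta|^2-\sigma\bigr|}{\sigma}.
\]
By \eqref{e:mom} and the Cauchy--Schwarz inequality, the mean above is therefore at most
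\[
\E\tr_{k+1}H+L(\sqrt a+\sqrt b)+o(1),
\]
where $L$ may depend on $\theta$ but not on $\nu$. Since $\sigma\le B$,
\[
L(\sqrt a+\sqrt b)-\nu a-\nu b/\sigma\le L^2(1+B)/(4\nu).
\]
It remains to use the bounds on $\tr_{k+1}H$.
\end{proof}

A \emph{crossing} of a trajectory is a time interval in $[2,\infty)$ during which, for some integer $j$, the coordinate $z$ goes from $6j+1$ to $6j-1$ and stays between these values.

\begin{lem}\label{l:cross}
For all sufficiently large $\nu$, every crossing on which $\sigma>0$ contains an interval over which $J/\sqrt\sigma$ is multiplied by at most $8\alpha$.
\end{lem}

\begin{proof}
By \eqref{e:speed}, during a crossing each $w$ is either \emph{slow}, with $|w|\le\alpha$, or \emph{fast}, with $\bigl||w|-2\bigr|\le\alpha$. At the start all are slow, and at the end all are fast. By \eqref{e:mom} there is a subinterval $I$ on which $E$ goes from $4\alpha^2$ to $1/2$ and stays between these values.

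At a time in $I$, let $\mu$ be the total weight of the fast vectors. From \eqref{e:mom} we get, for large $\nu$,
\[
\alpha^2/2\le\mu\le1/7,\qquad|v|\le\alpha+\sqrt{\mu\,\E|w|^2}+o(1)\le3/10 .
\]
Thus $|\delta|\le1/3$ for slow vectors and $|\delta|\ge3/2$ for fast ones. Hence $b\ge\alpha^2/C$, and \eqref{e:sigma} gives $\dot\sigma\ge\nu\alpha^2/C-B$ on $I$.

As $0<\sigma\le1/2$ on $I$, the length of $I$ is $o(1)$. Since $\dot J/J\le B$, the Jacobian grows over $I$ by a factor of at most $2$. On the other hand, $\sigma\le4\alpha^2$ at the start of $I$, and $\sigma\ge\frac12-\frac9{100}\ge\frac14$ at its end.
\end{proof}

\begin{prop}\label{p:J}
Given $T\ge2$, the following holds for all sufficiently large $\nu$. If a trajectory starts in $S$ and has $m$ disjoint crossings in $[2,T]$, then
\[
J(T)\le Be^{CT}(8\alpha)^m .
\]
\end{prop}

\begin{proof}
Along the trajectory $x(t)$, the definition of $\sigma$ gives
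\[
e^{-t}\frac d{dt}(e^tF)=V+\tfrac12|v|^2-\tfrac12\sigma .
\]
Integrating and using Lemma~\ref{l:u}(c), we obtain
\[
\tfrac12\int_0^1e^{t-1}\sigma\,dt=\cA_1(x(\cdot))-u(x(1),1)+o(1)\ge\eps/4+o(1).
\]
So $\sigma(t_0)\ge\eps/2$ for some $t_0\in[0,1]$. At this time $J/\sqrt\sigma\le B$.

Let $0<\theta<\eps/2$, and let $\nu$ be large in terms of $\theta$. Suppose first that $\sigma\ge\theta$ on $[t_0,T]$. Apply Lemma~\ref{l:cross} on the $m$ intervals it provides, and Lemma~\ref{l:key} on the rest of $[t_0,T]$. Since $\sigma(T)\le B$, the estimate follows.

Otherwise, let $t_1$ be the first time after $t_0$ with $\sigma=\theta$. Use Lemma~\ref{l:key} up to $t_1$, and $\dot J/J\le B$ afterwards. This gives $J(T)\le Be^{BT}\sqrt\theta$. We have $m\le2T$, because $z$ is $4$-Lipschitz along the trajectory for $t\ge2$. Hence it suffices to choose $\theta$ at the outset so that $Be^{BT}\sqrt\theta\le(8\alpha)^{2T}$.
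\end{proof}

\subsection{Proof of Theorem~\ref{t:transport}}
We may assume that $Z$ is smooth. Choose finitely many compactly supported vector fields that span the tangent spaces near its image. Let $\Psi_\omega$ be the time-one flow of their linear combination with coefficient vector $\omega$, where $\omega$ ranges over a small closed ball $\Omega$. All cycles $\Psi_\omega Z$ lie in one compact set $K_0$.

For each singular simplex $\phi$ of $Z$, the map $(\omega,y)\mapsto\Psi_\omega(\phi(y))$ is a submersion with compact domain. The preimage of a $k$-dimensional submanifold $\Sigma\subset X$ has dimension $\dim\Omega$ and volume at most $B\vol_k(\Sigma\cap K_0)$. Project it to $\Omega$ and apply the area formula. It follows that the average number of intersections of $\Psi_\omega Z$ with $\Sigma$ is at most
\begin{equation}\label{e:crofton}
B\vol_k(\Sigma\cap K_0),
\end{equation}
with $B$ independent of $\Sigma$.

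Given $T$, fix $\nu$ as in Proposition~\ref{p:J}. Put
\[
S_T=S\cap\Phi_T^{-1}(K_0),\qquad S_T^+=S_T\cap\{U\ge-T/2\}.
\]
The set $S_T$ lies in the ball of radius $3T+B$ about $p$. Since $\Ric\ge-(n-1)$ and $S$ is $\Gamma$-invariant, Bishop's inequality gives $\vol_kS_T\le Be^{3nT}$.

A trajectory starting in $S_T^+$ has $z(2)\ge-T/2-B$ and $z(T)\le-T+B$. So it has at least $T/12-B$ disjoint crossings. By Proposition~\ref{p:J},
\[
\vol_k\Phi_T(S_T)\le Be^{CT},\qquad\vol_k\Phi_T(S_T^+)\le Be^{CT}(8\alpha)^{T/12}.
\]
The constant $C$ here does not depend on $\eps$, while $\alpha\to0$ as $\eps\to0$. Fix $\eps=\eps(n)$ so small that the second bound is at most $Be^{-T}$.

Apply \eqref{e:crofton} to these two sets, simplex by simplex. By Markov's inequality and Sard's theorem, for large $T$ there is an $\omega$ with three properties: $\Psi_\omega Z$ is transverse to the image of the triangulation under $\Phi_T$, it misses $\Phi_T(S_T^+)$, and it meets $\Phi_T(S)$ at most $Be^{CT}$ times.

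The cycle $\Phi_T^{-1}\Psi_\omega Z$ is homologous to $Z$ and meets $S$ only where $U<-T/2$. Replacing $T$ by $2T$ proves the theorem with $\Lambda=2C+1$. \qed

\section{Nilpotency}\label{s:nil}

In this section we prove Theorems~\ref{C} and~\ref{A}. The use of valuations and of half-spaces to detect finite generation is in the spirit of \cite{BG,BR}.

\subsection{Algebraic lemmas}
Let $\Gamma$ be a finitely generated nilpotent group. The symbol $\Gamma'$ always denotes a subgroup of finite index. For a field $\K$ and a character $\rho\colon\Gamma'\to\K^*$, let $\K_\rho$ be the associated one-dimensional module. We use four standard facts.

\begin{enumerate}[(F1)]
\item Every homomorphism $\Gamma'\to\R$ extends uniquely to $\Gamma$, as the two groups have the same Malcev completion. If $\K$ has an absolute value, we write $\xi_\rho$ for the extension of $\log|\rho|$.
\item If $\rho\ne1$, then $H^*(\Gamma';\K_\rho)=0$. Indeed, this is clear if the center acts nontrivially. Otherwise one divides by the center and uses induction and the Hochschild--Serre spectral sequence.
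\item A finite-dimensional representation of $\Gamma$ over an algebraically closed field restricts on some $\Gamma'$ to a direct sum of representations, each a character times a unipotent representation. (The identity component of the Zariski closure is the product of a torus and a unipotent group.) We call these characters the \emph{weights}. Each weight occurs both as a submodule and as a quotient.
\item (Hall; see \cite{H} and \cite[Chapter 4]{LR}.) The ring $\Z\Gamma$ is Noetherian. If $\cO$ is a principal ideal domain, then every finitely generated $\cO\Gamma$-module $N$ has a free $\cO$-submodule $N_0$ such that $N/N_0$ is a torsion module with only finitely many nonzero primary components.
\end{enumerate}

\begin{lem}\label{l:alg}
Let $N$ be a finitely generated $\Z\Gamma$-module which is not finitely generated over $\Z$. Then there are a field $\K$ with a nonarchimedean absolute value, a character $\rho\colon\Gamma'\to\K^*$ with $\xi_\rho\ne0$, and a nonzero $\Gamma'$-homomorphism $N\to\K_\rho$.
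\end{lem}

\begin{proof}
Since $N$ is Noetherian, we may pass to a quotient and assume that all proper quotients of $N$ are finitely generated over $\Z$. Then every nonzero module endomorphism $\phi$ is injective. Otherwise both $\phi N$ and $N/\phi N$ would be proper quotients of $N$.

We may also assume that $\Gamma$ acts faithfully. It is infinite, so it has a central element $\tau$ of infinite order. If $N$ is killed by a prime number $p$, let $\cO=\mathbb F_p[\tau^{\pm1}]$. This ring acts faithfully, since its proper quotients are finite. Otherwise let $\cO=\Z$. In either case $N$ is torsion free over $\cO$, and $N/\pi N$ is finite for every prime $\pi$ of $\cO$.

Take $N_0$ as in (F4), and a prime $\pi$ for which $N/N_0$ has no $\pi$-torsion. Then $N_0/\pi N_0$ embeds in $N/\pi N$. Hence $N$ has finite rank over $\cO$.

Let $\K$ be the algebraic closure of the fraction field of $\cO$, and apply (F3) to $N\otimes_\cO\K\supset N$. Suppose all values of all weights are integral over the image of $\Z$ in $\K$. Then every element of $\Gamma'$ satisfies a monic integer polynomial on $N$. Since $\Gamma'$ is a product of finitely many cyclic subgroups, $N$ is finitely generated over $\Z$, a contradiction.

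So some value of some weight $\rho$ is not integral. As $\K$ is algebraic over a global field, this value has absolute value greater than $1$ for some nonarchimedean absolute value on $\K$. Compose the inclusion of $N$ with a quotient map onto $\K_\rho$.
\end{proof}

Now let $M$ be a closed manifold with nilpotent fundamental group $\Gamma$ and universal cover $X$. The groups $H^*(X/\Gamma';\K_\rho)$ are computed from the cochains $\phi$ on $X$ with $g^*\phi=\rho(g)\phi$ for $g\in\Gamma'$. Call $\rho$ \emph{visible in degree $i$} if the natural map
\[
H^i(X/\Gamma';\K_\rho)\to H^i(X;\K)
\]
is nonzero.

\begin{lem}\label{l:detect}
Let $l\ge0$.
\begin{enumerate}[(a)]
\item If $H_i(X;\Z)$ is not finitely generated for some $i\le l$, then some character $\rho$ with values in a nonarchimedean valued field and with $\xi_\rho\ne0$ is visible in a degree at most $l$.
\item If all these groups are finitely generated, then every weight of the action $g\mapsto g^*$ on $\bigoplus_{i\le l}H^i(X;\mathbb C)$ is visible in a degree at most $l$.
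\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the spaces $H^q(X;\K)$ with $q<i$ are finite-dimensional, and decompose over $\Gamma'$ as in (F3) with weights different from $\rho$. By (F2), the rows $q<i$ vanish in the Cartan--Leray spectral sequence for $H^*(X/\Gamma';\K_\rho)$. So every $\rho$-eigenvector in $H^i(X;\K)$ comes from $H^i(X/\Gamma';\K_\rho)$. Taking the least degree in which a given weight occurs proves (b).

For (a), take the least such $i$. The module $H_i(X;\Z)$ is finitely generated over the Noetherian ring $\Z\Gamma$. Lemma~\ref{l:alg} gives a $\rho$-eigenvector in $\operatorname{Hom}(H_i(X;\Z),\K)$ with $\xi_\rho\ne0$.

The spaces $H^q(X;\K)$ for $q<i$ and $\operatorname{Ext}(H_{i-1}(X;\Z),\K)$ are finite-dimensional. The eigenvalues of elements of $\Gamma$ on them are integral over $\Z$, and so are their inverses. Hence they have absolute value $1$. After shrinking $\Gamma'$, these spaces decompose as in (F3) with weights different from $\rho$. By (F2) and the universal coefficient sequence, the eigenvector lifts to an eigenvector in $H^i(X;\K)$. The first paragraph now applies.
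\end{proof}

\begin{lem}\label{l:homotopy}
Suppose that $H_i(X;\Z)$ is finitely generated for $i\le l$, and that every weight $\rho$ in Lemma~\ref{l:detect}(b) has $\xi_\rho=0$. Then some $\Gamma'$ acts nilpotently on $H_i(X;\Z)$ and on $\pi_iM$ for $2\le i\le l$.
\end{lem}

\begin{proof}
Elements of $\Gamma$ act on homology modulo torsion by integer matrices whose eigenvalues all have modulus $1$. By Kronecker's theorem these are roots of unity, so the weights have finite image. Choose $\Gamma'$ in their common kernel and acting trivially on the finite torsion subgroups. It acts nilpotently on homology in degrees at most $l$.

For homotopy groups, use induction on $i$. The $(i-1)$-st Postnikov stage $Q$ of $X/\Gamma'$ is a nilpotent space. So $\Gamma'$ acts nilpotently on the homology of its universal cover $\tilde Q$ \cite[Section II.2]{HMR}. The exact sequence $H_{i+1}(\tilde Q)\to\pi_iM\to H_i(X)$ completes the step.
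\end{proof}

\subsection{Proof of Theorem~\ref{C}}
By the theorem of Kapovitch and Wilking quoted in the introduction, $M$ has a cover of degree at most $C(n)$ with nilpotent fundamental group. Its diameter is at most $2C(n)\diam M$. Passing to it, we may assume that $\Gamma$ is nilpotent and that Theorem~\ref{t:transport} applies.

Let $\rho$ be a character with values in a valued field, visible in a degree $i\le n-k$. We claim that
\begin{equation}\label{e:claim}
\xi_\rho=0\ \text{ if the absolute value is nonarchimedean},\qquad\|\xi_\rho\|\le\Lambda\ \text{ if }\K=\mathbb C .
\end{equation}
Suppose $\eta=\|\xi_\rho\|>0$; then $i\ge1$. Let $U$ be the height function of $\xi_\rho/\eta$.

Represent a class in $H^i(X/\Gamma';\K_\rho)$ by a cocycle $\phi$ on the cell structure dual to the triangulation. It assigns a coefficient $\phi_\Delta$ to each cooriented $(n-i)$-simplex $\Delta$ of $X$. There are finitely many $\Gamma'$-orbits of simplices, so equivariance gives
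\[
|\phi_\Delta|\le Be^{\eta U(x)}\qquad\text{for }x\in\Delta .
\]
The value of $\phi$ on a transverse cycle is the signed sum of these coefficients over the intersection points. By Theorem~\ref{t:transport}, for every integral cycle $Z$ and all large $T$,
\[
|\phi(Z)|\le Be^{-\eta T}\qquad\text{or}\qquad|\phi(Z)|\le Be^{(\Lambda-\eta)T}
\]
in the nonarchimedean and the complex case respectively. If \eqref{e:claim} failed, every such $\phi$ would vanish on all cycles and hence in $H^i(X;\K)$. This proves the claim.

By \eqref{e:claim} and Lemma~\ref{l:detect}(a), the groups $H_i(X;\Z)$ are finitely generated for $i\le n-k$. Since $X$ is simply connected, Serre's theorem gives part (i).

Part (ii) follows by the integrality argument of \cite[Section 3]{KPT}. By (F1), the moduli of the eigenvalues of $g\in\Gamma$ on $\bigoplus_{i\le n-k}H^i(X;\mathbb C)$ are exactly the numbers $e^{\xi_\rho(g)}$, where $\rho$ runs over the weights. The group $\Gamma$ is generated by elements with $d(p,gp)\le2\diam M$. For these, Lemma~\ref{l:detect}(b) and \eqref{e:claim} give
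\[
|\xi_\rho(g)|\le2\Lambda\diam M .
\]
Only finitely many monic integer polynomials of degree at most $b$ have all their roots in the disc of radius $2$. So if $\diam M$ is small in terms of $n$ and $b$, then $\xi_\rho(g)=0$ for all these generators. Hence $\xi_\rho=0$ for every weight, and Lemma~\ref{l:homotopy} applies. \qed

\subsection{Proof of Theorem~\ref{A}}
By Theorem~\ref{C}(i), the Betti numbers of $X$ in degrees at most $n-k$ are finite. They do not depend on the metric, so Theorem~\ref{C}(ii) applies as well. This proves (i).

For (ii), pass to an oriented finite cover whose fundamental group $\Gamma$ is nilpotent and acts nilpotently on $H_i(X;\Z)$ for $i\le n-k$. The preceding proof provides such a cover. Let $\rho\ne1$ be a character of any $\Gamma'$ over any field. By (F2) and the Cartan--Leray spectral sequence,
\[
H^i(X/\Gamma';\K_\rho)=0\qquad\text{for }i\le n-k .
\]
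The same holds for $\rho^{-1}$, so Poincar\'e duality gives vanishing for $i\ge k$.

If $2k\le n+1$, these ranges cover all degrees. If $2k=n+2$, only the degree $n/2$ remains. The dimension of that group is $[\Gamma:\Gamma']\,|\chi(M)|$, which is zero by assumption.

Thus no nontrivial character is visible in any degree. By Lemma~\ref{l:detect}, all homology groups of $X$ are finitely generated and all weights are trivial. Only finitely many of these groups are nonzero, so the proof of Lemma~\ref{l:homotopy} gives one subgroup $\Gamma'$ that works for every $l$. Then $X/\Gamma'$ is a nilpotent space. \qed

\section{Proof of the Sharpness Theorem}\label{s:ex}

We follow Anderson's idea \cite{An} of performing surgery on a collapsing fiber. The curvature estimate is due to Reiser and Wraith \cite[Theorem C and its construction in Sections 3--4]{RW}, and we use it in the following form.

Let $p,q\ge2$ and $k\ge\max\{p,q\}+2$. Let $D$ be a small geodesic ball in a round $(q+1)$-sphere. If the radius of the round sphere $\mathbb S^p$ is sufficiently small, then $\mathbb S^p\times D$ can be replaced by $D^{p+1}\times\mathbb S^q$ preserving $\Ric_k>0$. The product metric is unchanged outside an arbitrarily small neighborhood of $\mathbb S^p\times D$.

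Take $q=i$, $p=n-i-1\ge i$ and $k=p+2=n-i+1$. Let $N$ be the torus $T^{i+1}$ with an open ball removed, and put
\[
M=(\mathbb S^p\times N)\cup_{\mathbb S^p\times\mathbb S^i}(D^{p+1}\times\mathbb S^i).
\]

On $\R^{i+1}/10\Z^{i+1}$ choose metrics that converge smoothly to the flat one and have constant positive curvature near a closed ball of radius $2$. They are obtained by cutting off round metrics of large radius in normal coordinates. For each of them, take the product with a sufficiently small $\mathbb S^p$ and perform the surgery over the concentric ball of radius $1$. This gives metrics on $M$ with $\Ric_k\ge-\kappa_j$, where $\kappa_j\to0$.

The part of $M$ that replaces the product over the ball of radius $2$ has positive Ricci curvature. Its boundary has outward mean curvature tending to $i/2$. By the usual focal point comparison, its points lie within a bounded distance of this boundary. So the diameters stay bounded. After rescaling, we see that $M$ has almost nonnegative $\Ric_k$.

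The projections $\mathbb S^p\times N\to N$ and $D^{p+1}\times\mathbb S^i\to\mathbb S^i=\partial N$ define a retraction of $M$ onto a copy of $N$. By van Kampen's theorem it induces an isomorphism $\pi_1M\to\pi_1N=\Z^{i+1}$. The universal cover of $N$ is $\R^{i+1}$ with a lattice of balls removed, so $\pi_iN\cong\Z[\Z^{i+1}]$. This module is a direct summand of $\pi_iM$. \qed

\section{Open questions}\label{s:open}

\subsection{The remaining even-dimensional case}
A closed nilpotent manifold with infinite fundamental group has vanishing Euler characteristic, by (F2) applied to a nontrivial character. So, when $\pi_1M$ is infinite, the hypothesis $\chi(M)=0$ in Theorem~\ref{A}(ii) is necessary for its conclusion. We do not know whether it holds automatically in dimensions above four.

\begin{quest}
Let $n\ge6$ be even. Suppose $M^n$ has almost nonnegative $\Ric_{n/2+1}$ and infinite fundamental group. Is $\chi(M)=0$?
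\end{quest}

\subsection{Uniformity}
The Betti numbers enter the proof of Theorem~\ref{C}(ii) only as degrees of characteristic polynomials.

\begin{quest}
In the full range $i\le n-k$, can the diameter threshold and the index in Theorem~\ref{C}(ii) both be chosen in terms of $n$ alone?
\end{quest}

\end{document}
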